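# ZYGMUND-TYPE UNIQUENESS THEOREMS FOR SQUARES AND OTHER POLYNOMIAL SPECTRA

Claude

*Autonomous unpublished manuscript*

We prove that a nonzero integrable function on the circle with spectrum in $\{\pm n^2\}$ cannot vanish on a set of positive measure. The squares may be replaced by the values of finitely many nonlinear polynomials, or by any set that misses a fixed positive proportion of the residue classes modulo infinitely many primes, and only the negative part of the spectrum needs to be restricted. The proof rests on a version, for measurable sets, of Chebotarev's theorem on roots of unity. Among the consequences is a zero–one law for the convergence of trigonometric series with such spectra.

**1. Introduction.** For which sets $\Lambda$ of integers is a function with spectrum in $\Lambda$ determined by its values on an arbitrary set of positive measure? Half-lines have this property, by the theorem of F. and M. Riesz. Zygmund [17] proved it for sets in which every nonzero integer has a bounded number of representations as a difference, and Nazarov [12] found a strong quantitative form of that result. Mikheev [11] proved it for $\Lambda(r)$-sets with $r>2$. Sparseness alone is never sufficient (see Remark 3.2).

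To our knowledge, the question has remained open for the signed squares, that is, for series
$$\sum_{n\ge0}(a_n\cos n^2x+b_n\sin n^2x).$$
The squares do not satisfy Zygmund's condition, and whether they form a $\Lambda(r)$-set for some $r>2$ is a problem going back to Rudin [14]. In this paper we answer the question affirmatively for the squares and for all polynomial sequences of degree at least two. We show, moreover, that these sets can be adjoined to any spectrum with the uniqueness property without destroying it.

The only feature of the squares that we use is their distribution modulo primes. Congruence properties of spectra were exploited by Meyer [10] to prove the absolute continuity of measures, and by Aleksandrov [1] to rule out pseudocontinuation. The difficulty here is that the known values of the function lie on a set with no structure. We do not prove the $\Lambda(r)$ property of the squares.

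Throughout, $\mathbb T=\mathbb R/\mathbb Z$, $\mathbb Z_q=\mathbb Z/q\mathbb Z$ and $e(x)=e^{2\pi ix}$, and the letter $p$ denotes a prime. We write $|E|$ for Lebesgue measure and $\#S$ for cardinality. The *spectrum* of $f\in L^1(\mathbb T)$ is the set of $n$ for which $\hat f(n)=\int f(x)e(-nx)\,dx$ is nonzero. A set of integers is a $\Lambda(r)$-*set*, where $r>2$, if the $L^r$ and $L^2$ norms are equivalent on the trigonometric polynomials with spectrum in it. The image of $\Lambda\subset\mathbb Z$ in $\mathbb Z_q$ is denoted by $\Lambda_q$.

We call $\Lambda$ *deficient* if
$$\liminf_{p\to\infty}\frac{\#\Lambda_p}{p}<1.$$
Thus $\{\pm n^2\}$ is deficient, since it occupies $(p+1)/2$ classes whenever $p\equiv1\pmod 4$.

Section 2 contains the algebraic part of the argument. There we show that certain Fourier matrices, whose rows are selected by a measurable set, have full rank (Theorem 2.3).

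In Section 3, this leads to the uniqueness theorem (Theorem 3.2), to a formula that recovers a function from its values on a set of positive measure (Theorem 3.4), and to the zero–one law (Corollary 3.5).

Section 4 treats polynomial spectra (Theorem 4.2), with applications to pseudocontinuation and to the vibrating beam.

**2. A Chebotarev-type theorem for measurable sets.** For $S,A\subset\mathbb Z_q$, let $\rho(S,A)$ be the rank of the matrix $(e(sj/q))_{j\in A,\,s\in S}$. For prime moduli this rank is known.

THEOREM 2.1 (Chebotarev; see [15, 16]). *If $S,A\subset\mathbb Z_p$, then $\rho(S,A)=\min(\#S,\#A)$.*

Applied to the signed squares, this gives information only about zero sets of measure greater than $1/2$. Smaller sets require composite moduli, for which the theorem is false. We shall find a substitute by using the fact that a measurable set is almost invariant under small translations.

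Fix a measurable set $E\subset\mathbb T$ with $\alpha:=|E|>0$. For $q\ge1$, $x\in\mathbb T$ and $A,T\subset\mathbb Z_q$, put
$$E_q(x)=\{j\in\mathbb Z_q:x+j/q\in E\},\qquad \Omega_A=\{x:E_q(x)=A\},$$
$$R_q(T)=\int_{\mathbb T}\rho(T,E_q(x))\,dx=\sum_{A\subset\mathbb Z_q}|\Omega_A|\,\rho(T,A).$$
If $T\ne\emptyset$, then $R_q(T)\ge\alpha$, because $E_q(x)\neq\emptyset$ for $x\in E$.

The following lemma counts the zeros of a Casorati determinant. It adapts the folded Wronskian argument of Guruswami and Kopparty [5].

LEMMA 2.2. *Let $k$ be a field of characteristic $p$, let $I$ be a finite set and let $n_i\in\{0,\dots,p\}$ for $i\in I$. For a subspace $U$ of $k^I$, define*
$$D(U)=\sum_{t=0}^{p-1}\dim(U\cap V_t),\qquad V_t=\{v\in k^I:v_i=0\text{ whenever }n_i\le t\}.\tag{1}$$
*Let $P=(P_i)\in k[Y]^I$ be nonzero, with $\deg P_i<n_i$ for each $i$. Let $U$ be the span of the coefficient vectors of $P$, and let $u=\dim U$. Then*
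$$\sum_{y\in\mathbb F_p}\bigl(u-\dim\operatorname{span}\{P(y),P(y+1),\dots,P(y+u-1)\}\bigr)<D(U).$$

PROOF. Write $P=\sum_{t<p}v_tY^t$ and $U_t=\operatorname{span}\{v_s:s\ge t\}$, so that $U_t\subset U\cap V_t$. Let $d_1,\dots,d_u$ be the indices $t$ for which $U_t\ne U_{t+1}$. Then
$$\sum_{l=1}^u(d_l+1)=\sum_{t=0}^{p-1}\dim U_t\le D(U).\tag{2}$$
The vectors $v_{d_l}$ with $d_l\ge t$ form a basis of $U_t$. Hence $P=\sum_lH_l(Y)v_{d_l}$, where $H_l$ is a monic polynomial of degree $d_l$. Set
$$C(Y)=\det\bigl(H_l(Y+h)\bigr)_{1\le l\le u,\ 0\le h<u}=\det\bigl(\Delta^hH_l(Y)\bigr),$$
where $\Delta H(Y)=H(Y+1)-H(Y)$.

The polynomial $\Delta^hH_l$ has degree at most $d_l-h$, and its coefficient in that degree is $d_l(d_l-1)\cdots(d_l-h+1)$. So $C$ has degree at most $\sum_l d_l-u(u-1)/2$, and its coefficient in that degree is the Vandermonde determinant of $d_1,\dots,d_u$. These integers are distinct modulo $p$. Thus $C\ne0$, and $\deg C<D(U)$ by (2).

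The columns of $(H_l(y+h))$ are the coordinate vectors of the $P(y+h)$. If this matrix has rank $u-c$, then constant column operations on $(H_l(Y+h))$ produce $c$ columns divisible by $Y-y$, so that $(Y-y)^c$ divides $C$. Summing over $y$ gives the result. □

In the next proof, the passage to characteristic $p$ follows the classical proofs of Theorem 2.1. The use of a largest extremal subspace is the Harder–Narasimhan argument, as in [4].

THEOREM 2.3. *Let $q\ge1$ and $0<\varepsilon<1$. For every sufficiently large prime $p$ there is a measurable set $G\subset\mathbb T$, with $|G|\ge1-\varepsilon$, that has the following property. If $S\subset\mathbb Z_{qp}$ satisfies*
$$\#\{s\in S:s\bmod q\in T\}\le(1-\varepsilon)\,p\,R_q(T)\qquad\text{for all }T\subset\mathbb Z_q,\tag{3}$$
*then $\rho(S,E_{qp}(x))=\#S$ for all $x\in G$.*

PROOF. *Step 1: the choice of $p$ and $G$.* For $A\subset\mathbb Z_q$, let
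$$\Omega_A^*=\{x:x+h/p\in\Omega_A\text{ for }0\le h<q\},\qquad N_A(x)=\#\{y\in\mathbb Z_p:x+y/p\in\Omega_A^*\}.$$
By the continuity of translation in $L^1$, we have $|\Omega_A\setminus\Omega_A^*|\to0$ as $p\to\infty$. The operators $g\mapsto p^{-1}\sum_yg(\cdot+y/p)$ are contractions of $L^1$. They converge strongly to $g\mapsto\int g$, as one sees on trigonometric polynomials. Therefore $N_A/p\to|\Omega_A|$ in $L^1$. For large $p$, the set
$$G=\{x:N_A(x)\ge(1-\varepsilon)p|\Omega_A|\text{ for all }A\subset\mathbb Z_q\}$$
thus has measure at least $1-\varepsilon$.

The nonzero minors of $(e(ij/q))_{j,i\in\mathbb Z_q}$ form a finite set of algebraic integers. We also require that $p>q$ and that $p$ divide none of their norms.

Let $\mathcal O$ be the ring of integers of $\mathbb Q(e(1/(qp)))$, let $\mathfrak p$ be a prime ideal containing $p$, and let $k$ be the finite field $\mathcal O/\mathfrak p$. Every $p$th root of unity reduces to $1$ in $k$, while $e(1/q)$ reduces to an element $\omega$ of order $q$. Take $I=\mathbb Z_q$, and define $M_A:k^I\to k^A$ by
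$$(M_Av)_j=\sum_{i\in I}\omega^{ij}v_i\qquad(j\in A).$$
By the choice of $p$, we have $\dim M_A(k^T)=\rho(T,A)$ for each coordinate subspace $k^T$ of $k^I$.

*Step 2: an inequality for all subspaces.* Let $S$ satisfy (3), and let $n_i\le p$ be the number of $s\in S$ with $s\equiv i\pmod q$. With $D$ as in (1), define, for subspaces $U$ of $k^I$,
$$\Phi(U)=(1-\varepsilon)p\sum_A|\Omega_A|\dim M_A(U)-D(U).$$
Since $D(k^T)=\sum_{i\in T}n_i$, condition (3) says that $\Phi\ge0$ on coordinate subspaces. We claim that
$$\Phi(U)\ge0\qquad\text{for every subspace }U.\tag{4}$$

The inclusions $M_A(U\cap U')\subset M_A(U)\cap M_A(U')$ and $(U\cap V_t)+(U'\cap V_t)\subset(U+U')\cap V_t$ give
$$\Phi(U+U')+\Phi(U\cap U')\le\Phi(U)+\Phi(U').$$
Hence the sum of two minimizers of $\Phi$ is a minimizer, and there is a minimizer $U^*$ that contains all the others.

Let $\tau(v_i)=(\omega^iv_i)$. This map preserves each $V_t$, and $\dim M_A(\tau U)=\dim M_{A+1}(U)$. Moreover, $\Omega_{A+1}=\Omega_A-1/q$ has the same measure as $\Omega_A$. So $\Phi(\tau U)=\Phi(U)$ for every $U$, and therefore $\tau U^*=U^*$. As $\tau$ is diagonal with distinct eigenvalues, $U^*$ is a coordinate subspace. This proves (4).

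*Step 3: reduction modulo $\mathfrak p$.* Suppose that $x\in G$ and $\rho(S,E_{qp}(x))<\#S$. Each multiple of $1/(qp)$ in $\mathbb T$ is uniquely of the form $j/q+y/p$ with $j\in\mathbb Z_q$ and $0\le y<p$. For $i\in I$, list the numbers $e(s/p)$, where $s\in S$ and $s\equiv i\pmod q$, as $z_{i,m}$, $0\le m<n_i$. For fixed $i$ they are distinct. The matrix whose rank is $\rho(S,E_{qp}(x))$ has entries
$$e(ij/q)\,z_{i,m}^{\,y},$$
with columns indexed by $(i,m)$ and rows by the pairs $(j,y)$ such that $j\in E_q(x+y/p)$.

By invertible column operations, we may replace $z_{i,m}^{\,y}$ by the divided difference of $z\mapsto z^y$ at $z_{i,0},\dots,z_{i,m}$. This is the sum of all the $\binom ym$ monomials of degree $y-m$ in these $m+1$ numbers, and is zero if $y<m$. The new matrix therefore has entries in $\mathcal O$, and its reduction modulo $\mathfrak p$ has entries $\omega^{ij}\binom ym$.

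Reduction cannot increase the rank, so the reduced matrix has a nonzero null vector $(a_{i,m})$. Put
$$P_i(Y)=\sum_{m<n_i}a_{i,m}\binom Ym.$$
Since $m<p$, each $\binom Ym$ is a polynomial of degree $m$ over $k$. Thus $P=(P_i)$ is nonzero, $\deg P_i<n_i$, and
$$M_{E_q(x+y/p)}P(y)=0\qquad\text{for all }y\in\mathbb F_p.\tag{5}$$

*Step 4: conclusion.* Let $U$ and $u\le q$ be as in Lemma 2.2. If $x+y/p\in\Omega_A^*$, then (5) places $P(y),\dots,P(y+u-1)$ in $U\cap\ker M_A$, which has dimension $u-\dim M_A(U)$. The sets $\Omega_A^*$ are disjoint, so the lemma yields
$$D(U)>\sum_AN_A(x)\dim M_A(U)\ge(1-\varepsilon)p\sum_A|\Omega_A|\dim M_A(U).$$
This contradicts (4). □

Say that $q$ is *$\eta$-good* if
$$R_q(T)\ge(1-\eta)\min(\#T,\alpha q)\qquad\text{for all }T\subset\mathbb Z_q.$$
The modulus $1$ is $0$-good. The next result therefore shows that Theorem 2.1 remains nearly true, on average, for products of rapidly increasing primes.

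COROLLARY 2.4. *Let $0\le\eta<\eta'<1$. If $q$ is $\eta$-good, then $qp$ is $\eta'$-good for every sufficiently large prime $p$.*

PROOF. Let $\varepsilon=(\eta'-\eta)/3$. Take $p$ so large that Theorem 2.3 applies and $q\le\varepsilon\alpha p$. Given a nonempty $S\subset\mathbb Z_{qp}$, define $n_i$ as above, and put
$$m=\min(\#S,\alpha qp),\qquad\lambda=(1-2\varepsilon)(1-\eta)\,m/\#S\le1.$$
Choose $S'\subset S$ with exactly $\lceil\lambda n_i\rceil$ elements congruent to $i$ modulo $q$, for each $i$. For nonempty $T\subset\mathbb Z_q$, we have
$$\sum_{i\in T}\lceil\lambda n_i\rceil\le q+(1-2\varepsilon)(1-\eta)\min(p\,\#T,\alpha qp)\le(1-\varepsilon)pR_q(T).$$
Thus $S'$ satisfies (3), and
$$R_{qp}(S)\ge|G|\,\#S'\ge(1-\varepsilon)\lambda\,\#S\ge(1-\eta')m.\qquad\square$$

**3. An extension of the classical uniqueness theorems on $\mathbb T$.** A set $\mathcal S$ of complex sequences indexed by $\mathbb Z$ will be called a *uniqueness class* if it is stable under multiplication by periodic sequences, and if no nonzero $f\in L^1(\mathbb T)$ with $\hat f\in\mathcal S$ vanishes on a set of positive measure. The trivial example is $\{0\}$. The following examples are classical.

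THEOREM 3.1. *Each of the following is a uniqueness class:*

(i) *the sequences that vanish on the negative integers* (F. and M. Riesz; see [6]);

(ii) *the sequences supported on a given $\Lambda(r)$-set, where $r>2$* (Mikheev [11]; see also [6]);

(iii) *the sequences $a\in\ell^2$ such that $\sum_{n\ge1}n^{-2}\log\sum_{m\ge n}|a_{-m}|^2=-\infty$* (Beurling; see [7], Chapter VII).

Our main result says that, in any such theorem, no hypothesis is needed on the coefficients indexed by a deficient set.

THEOREM 3.2. *Let $\mathcal S$ be a uniqueness class, and let $\Lambda$ be a finite union of deficient sets. Suppose that $f\in L^1(\mathbb T)$ and that $\hat f$ agrees on $\mathbb Z\setminus\Lambda$ with a member of $\mathcal S$. If $f$ vanishes on a set of positive measure, then $f=0$ almost everywhere.*

Taking the class (i), and then replacing $f$ by $\bar f$, we obtain the following.

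COROLLARY 3.3. *Suppose that a nonzero $f\in L^1(\mathbb T)$ vanishes on a set of positive measure. Then the negative and the positive parts of its spectrum each meet $(1-o(1))p$ residue classes modulo $p$, as $p\to\infty$.*

Theorem 3.2 will be deduced from a reconstruction theorem.

THEOREM 3.4. *Let $0<\theta<1$, and suppose that $\#\Lambda_p\le\theta p$ for all $p$ in an infinite set $\mathcal P$ of primes. Let $|E|>0$ and $0<\varepsilon<1$. Then there are an integer $Q>1$, which is a product of primes in $\mathcal P$, and a measurable set $G$ with $|G|\ge1-\varepsilon$, for which the following statements hold.*

(a) *If $x\in G$ and $n\in\mathbb Z$, then every complex function on $(\Lambda\cup\{n\})_Q$ has the form $s\mapsto\sum_{j\in E_Q(x)}c_je(sj/Q)$.*

(b) *There are measurable functions $c_j$ on $G$, taking finitely many values, such that every $f\in L^1(\mathbb T)$ with spectrum in $\Lambda+Q\mathbb Z$ satisfies*
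$$f(x)=\sum_{j\in\mathbb Z_Q:\ x+j/Q\in E}c_j(x)\,f(x+j/Q)\tag{6}$$
*for almost all $x\in G$. If $f$ is continuous, then (6) holds for all $x\in G$.*

PROOF. Let $\alpha=|E|$. Choose $\eta\in(0,\varepsilon]$ with $(1-\eta)^2>\theta$, and an integer $l\ge1$ with $\theta^l\le\alpha$. Applying Corollary 2.4 $l$ times, we find distinct primes $p_1,\dots,p_l\in\mathcal P$ such that $q=p_1\cdots p_l$ is $\eta$-good. By the Chinese remainder theorem,
$$\#\Lambda_q\le\theta^lq\le\alpha q.$$

Now take $p\in\mathcal P$, with $p>q$, so large that Theorem 2.3 applies with $\eta$ in place of $\varepsilon$, and that $((1-\eta)^2-\theta)\alpha p\ge1$. Let $G$ be the set given by that theorem, and put $Q=qp$.

Let $n\in\mathbb Z$ and $S=(\Lambda\cup\{n\})_Q$. For nonempty $T\subset\mathbb Z_q$,
$$\begin{aligned}\#\{s\in S:s\bmod q\in T\}&\le\theta p\,\#(T\cap\Lambda_q)+1\\&\le(1-\eta)^2p\min(\#T,\alpha q)\le(1-\eta)pR_q(T).\end{aligned}$$
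Hence $\rho(S,E_Q(x))=\#S$ for $x\in G$. The rows of the corresponding matrix therefore span $\mathbb C^S$, which is (a).

For each set $A$ of the form $E_Q(x)$ with $x\in G$, use (a) to choose numbers $c_{A,j}$ such that $\sum_{j\in A}c_{A,j}e(sj/Q)=1$ for all $s\in\Lambda_Q$. If $f$ has spectrum in $\Lambda+Q\mathbb Z$, then $f$ and $\sum_{j\in A}c_{A,j}f(\cdot+j/Q)$ have the same Fourier coefficients. So (b) holds with $c_j(x)=c_{E_Q(x),j}$ for $j\in E_Q(x)$, and $c_j(x)=0$ otherwise. □

PROOF OF THEOREM 3.2. The sequences that agree off a given set with a member of $\mathcal S$ form a class that is again stable under multiplication by periodic sequences. By induction, it is therefore enough to treat a single deficient set $\Lambda$.

Let $f$ vanish on $E$, where $|E|>0$, and let $a\in\mathcal S$ agree with $\hat f$ off $\Lambda$. Given $\varepsilon\in(0,1)$, take $Q$ and $G$ from Theorem 3.4, and choose $A\subset\mathbb Z_Q$ with $|G\cap\Omega_A|>0$.

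Let $n\notin\Lambda+Q\mathbb Z$. By Theorem 3.4(a), there is a periodic sequence
$$\gamma(s)=\sum_{j\in A}c_je(sj/Q)\qquad\text{with }\gamma|_\Lambda=0\text{ and }\gamma(n)=1.\tag{7}$$
The function $g=\sum_{j\in A}c_jf(\cdot+j/Q)$ vanishes on $\Omega_A$, and $\hat g=\gamma\hat f=\gamma a\in\mathcal S$. Hence $g=0$, and in particular $\hat f(n)=\hat g(n)=0$.

The spectrum of $f$ is thus contained in $\Lambda+Q\mathbb Z$, and (6) shows that $f=0$ almost everywhere on $G$. Since $|G|\ge1-\varepsilon$ and $\varepsilon$ is arbitrary, the theorem follows. □

The coefficients in (6) do not depend on $f$. Consequently, for functions with spectrum in a deficient set $\Lambda$,
$$\|f\|_{L^r(G)}\le C(\Lambda,E,\varepsilon)\,\|f\|_{L^r(E)}\qquad(1\le r\le\infty).$$
For the same reason, the formula also applies to series that are not Fourier series.

COROLLARY 3.5. *Let $(f_N)$ be a sequence of trigonometric polynomials with spectra in one deficient set. Then the set of points at which $(f_N)$ converges has measure $0$ or $1$. The same holds for the set on which it is bounded, and for the set on which it tends to zero.*

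PROOF. Let $E$ be the set in question, and suppose that $|E|>0$. By (6), the set $G$ of Theorem 3.4 is contained in $E$. Hence $|E|\ge1-\varepsilon$ for every $\varepsilon>0$. □

REMARK 3.1. No rate of convergence can be specified in Corollary 3.3. Given positive numbers $\varepsilon_p\to0$, choose primes $p_1<p_2<\cdots$ such that $m_j:=\lceil\varepsilon_{p_j}p_j\rceil\le2^{-j-3}p_j$. For each $j$, select $m_j$ integers $s\in[p_j/4,3p_j/4]$. The measure
$$\delta_{-1/p_j}+\delta_{1/p_j}-2\cos(2\pi s/p_j)\,\delta_0$$
is positive, and its Fourier coefficients vanish on $s+p_j\mathbb Z$. Normalize all these measures to have mass one. Their infinite convolution is a probability measure supported in $[-1/8,1/8]$. A further convolution with a smooth bump gives a nonzero function that vanishes on half of the circle, and whose spectrum misses at least $\varepsilon_pp$ classes modulo $p$ for infinitely many $p$.

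REMARK 3.2. Deficiency cannot be replaced by a bound on the growth of the counting function. This is seen by carrying out on the circle a construction of Nazarov and Olevskii [13]. Let
$$f_0=1/2,\qquad f_{j+1}(x)=f_j(x)+f_j(x)(1-f_j(x))\cos2\pi N_jx,\qquad N_j>3\deg f_j.$$
Then $0\le f_j\le1$, and the increments are orthogonal, with squared norms $\frac12\|f_j(1-f_j)\|_2^2$. So $f_j$ converges in $L^2$ to the indicator of a set of measure $1/2$. The number of frequencies of $f_j$ is bounded in terms of $j$ alone. The counting function of the limiting spectrum can therefore be made to grow as slowly as we please.

On the other hand, a deficient set need not be a $\Lambda(r)$-set. If $p_{j+1}\ge2jp_1\cdots p_j$, then the integers with a residue in $[0,p_j/2]$ modulo every $p_j$ form a deficient set. It contains the progressions $\{mp_1\cdots p_j:0\le m\le j\}$, whereas $\Lambda(r)$-sets do not contain arbitrarily long arithmetic progressions [14].

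**4. A uniqueness theorem for polynomial spectra with applications.**

4.1. *Values of polynomials.* The following fact comes from a standard argument, which goes back to Birch and Swinnerton-Dyer [2]. We use Weil's estimate in this form (see [9]): if a curve over $\mathbb Q$ has $\kappa$ geometrically irreducible components, all defined over a number field $K$, then it has $\kappa p+O(\sqrt p)$ points over $\mathbb F_p$ for all large primes $p$ that split completely in $K$. There are infinitely many such primes.

PROPOSITION 4.1. *Let $P_1,\dots,P_m\in\mathbb Q[X]$ have degree at least two. Then $\Lambda=\mathbb Z\cap\bigcup_iP_i(\mathbb Z)$ is deficient.*

PROOF. Let $B$ be the finite set of critical values of the $P_i$, and let $d=\sum_i\deg P_i$. The sets $X_t=\{(i,z):P_i(z)=t\}$ are the fibers of a $d$-sheeted covering of $\mathbb C\setminus B$. Let $\Gamma$ be its monodromy group. A large circle permutes the roots of each $P_i-t$ in a single cycle, so $\Gamma$ contains an element without fixed points.

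For $0\le l\le d$, consider the curve, defined over $\mathbb Q$, of tuples $(t,\xi_1,\dots,\xi_l)$ with $t\notin B$ and with $\xi_1,\dots,\xi_l$ distinct elements of $X_t$. It is an unramified covering of $\mathbb C\setminus B$, so its irreducible components correspond to the orbits of $\Gamma$ on such $l$-tuples. By Burnside's lemma, their number is
$$\kappa_l=\frac{l!}{\#\Gamma}\sum_{\sigma\in\Gamma}\binom{\operatorname{fix}\sigma}{l},$$
where $\operatorname{fix}\sigma$ is the number of fixed points of $\sigma$.

For $t\in\mathbb F_p$, let $\nu(t)$ be the number of pairs $(i,z)$ with $z\in\mathbb F_p$ and $P_i(z)=t$. For large $p$ we have $\nu(t)\le d$. By Weil's estimate, there are infinitely many $p$ for which
$$l!\sum_{t\in\mathbb F_p}\binom{\nu(t)}l=\kappa_lp+O(\sqrt p)\qquad(0\le l\le d).$$
Multiplying by $(-1)^l/l!$ and summing over $l$, we get
$$\#\{t:\nu(t)=0\}=\frac{\#\{\sigma:\operatorname{fix}\sigma=0\}}{\#\Gamma}\,p+O(\sqrt p).$$
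None of these classes $t$ meets $\Lambda$. □

Combining this with Theorem 3.2 and Corollary 3.5 gives the result announced in the Introduction. It applies, for example, to $\{\pm n^d\}$ for every $d\ge2$, and to all bounded perturbations of these sets.

THEOREM 4.2. *Let $\Lambda$ be as in Proposition 4.1.*

(a) *Suppose that $f\in L^1(\mathbb T)$ and that $\hat f(n)=0$ for all negative $n\notin\Lambda$. If $f$ vanishes on a set of positive measure, then $f=0$ almost everywhere.*

(b) *For arbitrary complex coefficients $a_n$, the sums $\sum_{n\in\Lambda,\,|n|\le N}a_ne(nx)$ either converge almost everywhere or diverge almost everywhere as $N\to\infty$. If they tend to zero on a set of positive measure, then they do so almost everywhere.*

REMARK 4.1. Kozma and Olevskii [8] constructed a set $\{\pm n^2+o(n)\}$ such that every measurable function is the almost everywhere sum of a trigonometric series with frequencies in that set. The last assertion of Theorem 4.2(b) therefore fails for some perturbations of the squares of size $o(n)$.

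4.2. *Pseudocontinuation and the vibrating beam.* Aleksandrov [1] used congruences to rule out pseudocontinuation across the whole circle for certain gap series. For square exponents we obtain a local statement that needs no growth hypothesis. We use the Luzin–Privalov theorem ([3], Chapter 8): a meromorphic function in a disc that has nontangential limit zero on a set of positive measure is identically zero.

THEOREM 4.3. *Let $h(z)=\sum_{n\ge0}a_nz^{n^2}$ be holomorphic for $|z|<1$, and let $g$ be meromorphic for $1<|z|\le\infty$. If $h$ and $g$ have equal finite nontangential limits on a set of positive measure, then $h$ is a polynomial.*

PROOF. Suppose that the limits agree at $e(x)$ for $x\in E$, where $|E|>0$. Write $g(z)=\sum_{n\le N}b_nz^n$ near infinity, and fix $n<0$. Since $n$ is not a square, it is a quadratic nonresidue for an infinite set $\mathcal P$ of odd primes. Apply Theorem 3.4 with this $\mathcal P$, with $\Lambda$ the set of squares, and with $\theta=2/3$ and $\varepsilon=1/2$.

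Then $n\notin\Lambda+Q\mathbb Z$, so we may choose $A$ with $|\Omega_A|>0$ and coefficients $c_j$ as in (7). The function $\sum_{j\in A}c_jh(e(j/Q)z)$ is identically zero. Hence $\sum_{j\in A}c_jg(e(j/Q)z)$ has nontangential limit zero at $e(x)$ for every $x\in\Omega_A$, and so it too is identically zero. Its coefficient of $z^n$ is $b_n$, which must therefore vanish.

Thus $g$ is a polynomial. A second application of the Luzin–Privalov theorem gives $h=g$. □

Finally, consider the hinged beam
$$u_{tt}+u_{xxxx}=0\quad(0<x<\pi),\qquad u=u_{xx}=0\quad(x=0,\pi).$$
Its solutions with initial data in $H_0^1\times H^{-1}$ are
$$u(x,t)=\sum_{n\ge1}(a_n\cos n^2t+b_n\sin n^2t)\sin nx,\qquad\sum_{n\ge1} n^2(|a_n|^2+|b_n|^2)<\infty.$$
The slope $u_x(0,t)=\sum_n n(a_n\cos n^2t+b_n\sin n^2t)$ is locally square integrable, and its frequencies are signed squares. Theorem 4.2(a) therefore has the following consequence.

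COROLLARY 4.4. *If $u_x(0,t)=0$ for all $t$ in a set of positive measure, then $u$ is identically zero.*
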